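# Stochastic mean curvature flow past singularities: a global sharp-interface limit with multiplicity one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider mean curvature flow with a normal forcing that is white in time and smooth in space, with constant variance $2\alpha\in(0,2)$. In every dimension we construct global martingale solutions starting from any set of finite perimeter. They are sharp-interface limits of a stochastic Allen–Cahn equation whose noise is not mollified in time. The noise forces the limit interface to have multiplicity one, so the energy convergence hypothesis of the deterministic BV theory holds automatically. The solutions have square-integrable second fundamental form, satisfy a sharp energy inequality, and coincide with classical solutions for as long as these exist.

## 1. Introduction

Let $\mathbb T=\mathbb R^d/\mathbb Z^d$ with $d\ge2$, and fix $T<\infty$. Let $B=(B^k)$ be independent Brownian motions and put $W_t(x)=\sum_k\xi_k(x)B^k_t$, where

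$$\xi=(\xi_k)\in C^\infty(\mathbb T;\ell^2),\qquad |\xi(x)|^2\equiv2\alpha,\qquad 0<\alpha<1. \tag{1}$$

This covers every stationary Gaussian noise that is white in time and has smooth spatial covariance with variance in $(0,2)$. Note that $\sum_k\xi_k\nabla\xi_k=0$.

We study the motion of a boundary with outward normal velocity $V$ given by

$$V\,dt=H\,dt+\circ\,dW_t(x). \tag{2}$$

Laws of this type go back to Kawasaki and Ohta [KO]. Our phase-field model is

$$du=\big[\Delta u+2\varepsilon^{-2}u(1-u^2)\big]dt+\varepsilon^{-1}(1-u^2)\circ dW. \tag{3}$$

This is the Allen–Cahn equation with a random bias between the wells $\pm1$. The problem is to continue (2) through singularities and to derive it from a phase-field model for all times. Without noise this was done in [ESS, Il].

### Previous results

- **Noise constant in space.** Funaki [Fu] and Weber [We] obtained sharp-interface limits for smooth flows, using time-mollified noise. The pathwise viscosity theory of Lions and Souganidis gives a global level-set flow; see [So].
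- **Space-dependent noise, short times.** The best result is that of Xu and Zhou [XZ]; see also [Yo]. They construct (2), and anisotropic versions of it, up to a short random time. On that interval they derive it from an Allen–Cahn equation with additive, time-mollified noise.
- **Space-dependent noise, all times.** For noise of transport type, Yip [Yi] and Röger and Weber [RW] proved tightness of approximations. They did not identify an equation for the limit.
- **Graphs.** Global solutions are known for graphs with spatially constant noise [HRR, DHR] and with coloured noise [DG, Da]. Wu and Zhang [WZ] treat graphs with a different, thermal noise amplitude.

To my knowledge, for space-dependent normal noise and general interfaces, neither global solutions nor a sharp-interface limit past singularities were known.

### Definitions

For $\chi\in BV(\mathbb T;\{0,1\})$ write

$$\mu=|\nabla\chi|,\qquad \nabla\chi=\nu\mu,\qquad \Pi=I-\nu\otimes\nu,\qquad \operatorname{Per}\chi=\mu(\mathbb T).$$

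We say that $\chi$ has *weak second fundamental form* $A\in L^2(\mu;\mathbb R^{d\times d}_{\rm sym})$, with $H=\operatorname{tr}A$, if

$$\int\Pi:\nabla X\,d\mu=\int H\,\nu\cdot X\,d\mu, \tag{4}$$

$$\int\big(A:\Phi+\nu_i\Pi_{jk}\partial_k\Phi_{ij}\big)d\mu=\int H\,\nu\cdot\Phi\nu\,d\mu \tag{5}$$

for all smooth vector fields $X$ and matrix fields $\Phi$ (compare [Hu]). For a smooth set, $A$ is the tangential gradient of the inner normal $\nu$, so balls have $H<0$. Identity (4) determines $H$, and then (5) determines $A$. Both are Radon–Nikodym derivatives of measures depending measurably on $\chi$, so they have jointly measurable versions. Put

$$q(A)=(1-\alpha)(\operatorname{tr}A)^2+\alpha|A|^2 .$$

**Definition 1.** A *BV solution* of (2) with data $(\chi_0,e_0)$ consists of a filtered probability space, Brownian motions $B^k$ on it, and an adapted process $\chi$ with paths in $C([0,T];L^1(\mathbb T;\{0,1\}))$, such that the following hold.

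(i) For a.e. $(\omega,t)$, $\chi_t$ has a weak second fundamental form, and
$$\mathbb E\Big[\sup_t\operatorname{Per}\chi_t+\int_0^T\!\!\int|A|^2d\mu_t\,dt\Big]<\infty .$$

(ii) For every smooth $\varphi$, almost surely for all $t$,
$$\int(\chi_t-\chi_0)\varphi=\int_0^t\!\!\int\big[(1-\alpha)H\varphi-\alpha\,\nu\cdot\nabla\varphi\big]d\mu_s\,ds+\sum_k\int_0^t\!\!\int\varphi\,\xi_k\,d\mu_s\,dB^k_s. \tag{6}$$

(iii) For every stopping time $\sigma\le T$ we have $\mathbb E\,\Xi_\sigma\le e_0$, where
$$\Xi_t=\operatorname{Per}\chi_t+\int_0^t\!\!\int\Big[q(A)-\tfrac12|\Pi\nabla\xi|^2\Big]d\mu_s\,ds. \tag{7}$$

Equation (6) is the Itô form of $d\chi=\mu\,(H\,dt+\circ\,dW)$. Indeed, moving a smooth boundary outward with speed $\xi_k$ changes $\int\varphi\xi_k\,d\mu$ at the rate $-\int[\xi_k\,\nu\cdot\nabla(\varphi\xi_k)+\varphi\xi_k^2H]\,d\mu$. Half the sum over $k$ is $-\alpha\int(\nu\cdot\nabla\varphi+H\varphi)\,d\mu$.

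**Definition 2.** A *classical solution* up to a stopping time $\sigma\le T$ is a continuous adapted $C^\infty(\mathbb T)$-valued Itô process
$$d\delta=b\,dt+\sum_k\bar\xi_k\,dB^k$$
with the following properties on $[0,\sigma]$.

- Every $C^j$ norm of $\delta$, $b$ and $\bar\xi$ is bounded by a deterministic constant.
- $|\nabla\delta|=1$ on $\{|\delta|<2\varrho\}$, for a deterministic $\varrho\in(0,1)$.
- On $\Sigma_t=\{\delta_t=0\}$ we have $b=\Delta\delta$ and $\bar\xi=\xi$.

We write $\bar\chi_t=1_{\{\delta_t>0\}}$.

Thus $\delta$ is a truncated signed distance function. Random bounds are handled by stopping. The Itô and Stratonovich formulations agree on $\Sigma_t$. With $\pi=x-\delta\nabla\delta$, the correction for $\sum_k\xi_k(\pi)\circ dB^k$ is $-\frac12\sum_k\nabla\xi_k(\pi)\cdot(\xi_k(\pi)\nabla\delta+\delta\nabla\bar\xi_k)$, which vanishes there by (1).

### Results

Let $\theta=2/(1+\alpha)\in(1,2)$ and define

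$$m(s)=\frac{c_\theta}{\varepsilon}\operatorname{sech}^{2\theta}\frac s\varepsilon,\qquad \int_{\mathbb R}m=1,\qquad E(r)=\int_{\mathbb T}m(r)\,\frac{1+|\nabla r|^2}2\,dx. \tag{8}$$

We take deterministic initial data $u_0^\varepsilon=\tanh(r_0^\varepsilon/\varepsilon)$, with $r_0^\varepsilon$ smooth and

$$u^\varepsilon_0\to2\chi_0-1\ \text{ in }L^1,\qquad E(r_0^\varepsilon)\to e_0<\infty. \tag{9}$$

Every $\chi_0\in BV(\mathbb T;\{0,1\})$ admits such data with $e_0=\operatorname{Per}\chi_0$. For a smooth set, take a truncated signed distance. In general, approximate by smooth sets with converging perimeters and take a diagonal sequence.

**Theorem A.** Assume (1) and (9). Every sequence $\varepsilon\to0$ has a subsequence along which the solutions of (3) and their driving noises can be realised on one probability space so that, almost surely, the noises converge and
$$u^\varepsilon\to2\chi-1\quad\text{in }C([0,T];L^1).$$
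The limit is a BV solution of (2) with data $(\chi_0,e_0)$. Moreover,

$$\mathbb E\int_0^T\Big|\int_{\mathbb T}\Big(\frac\varepsilon2|\nabla u^\varepsilon_t|^2+\frac{(1-(u_t^\varepsilon)^2)^2}{2\varepsilon}\Big)dx-\frac43\operatorname{Per}\chi_t\Big|\,dt\to0. \tag{10}$$

**Theorem B.** Let $\chi$ be a BV solution with $e_0=\operatorname{Per}\chi_0$. Let $\bar\chi$ be a classical solution up to $\sigma$, with the same filtration, noise and initial set. Then $\chi=\bar\chi$ on $[0,\sigma]$ almost surely.

Consequently, if the classical solution is defined in the filtration of $B$ and (9) holds with $e_0=\operatorname{Per}\chi_0$, then
$$\sup_{t\le\sigma}\|u_t^\varepsilon-(2\bar\chi_t-1)\|_{L^1}\to0$$
in probability, without passing to a subsequence.

Since $4/3$ is the surface tension, (10) says that the interface has multiplicity one. In the deterministic BV theory this is a hypothesis [LSt, LSi], and without noise it can fail [BS]. Here it holds even if $e_0>\operatorname{Per}\chi_0$.

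**Scope.** Assumption (1) is used throughout. It includes the unit variance $\alpha=\frac12$ of [HRR, DHR]. I do not treat larger or non-constant variance, or additive noise in (3), so the short-time theorem of [XZ] is not a special case. Uniqueness after singularities is not claimed.

### Method

The starting point is the idea of Bertini, Buttà and Pisante [BBP]. In Itô's formula for the diffuse area, the quadratic variation is controlled by the dissipated diffuse Willmore energy. This gives area and curvature bounds, to which geometric measure theory can be applied at fixed times.

In [BBP] the noise vanishes in the limit and the Itô correction is an error term. In (3) the correction is formally of order $\varepsilon^{-2}$. Three new steps deal with this.

1. With the noise-dependent weight (8), the correction and the drift combine into an exact coercive expression (Section 2). A favourable sign of this kind was found for graphs in [DHR].
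2. Itô's formula for a nonlocal quadratic functional excludes hidden interfaces (Section 4).
3. A corrector removes the energy that the noise feeds into the internal structure of the layer (Section 6).

Theorem B uses the relative entropy of Fischer, Hensel, Laux and Simon [FHLS].

Constants $C,c>0$ do not depend on $\varepsilon$. Integrals without a measure are over $\mathbb T$ with respect to $dx$.

## 2. The energy identity

As in [ESS, Il], write $u=\tanh(r/\varepsilon)$. Put

$$\beta=\frac{m'}{2m}=-\frac\theta\varepsilon\tanh\frac{\cdot}{\varepsilon},\qquad P=|\nabla r|^2-1,\qquad h=\Delta r+\beta P,\qquad \psi=\int_{-\infty}^r m(s)\,ds .$$

The functions $m,\beta$ and their derivatives are evaluated at $r$ unless an argument is shown. Equation (3) becomes

$$dr=\big[\Delta r+(1+\alpha)\beta P\big]dt+dW=(h+\alpha\beta P)\,dt+dW. \tag{11}$$

For each $\omega$, the function $r-W$ solves a semilinear heat equation with quadratic growth in the gradient. Its coefficients are smooth in space and Hölder continuous in time. Since $\beta$ is bounded, the maximum principle bounds $r-W$ on $[0,T]$. Classical theory [LSU, Ch. V] then gives a unique global solution, which is adapted and continuous in time with values in $C^\infty(\mathbb T)$. This justifies all uses of Itô's formula below, after localisation.

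We have $E=\int m(1+P/2)$. Define

$$\mathcal D=\int m\big(|D^2r|^2+\varepsilon^{-2}P^2\big).$$

The following bounds follow from the definitions, Cauchy–Schwarz and $1<\theta<2$:

$$\begin{gathered}
\int m\le2E,\qquad \int|\nabla\psi|=\int m|\nabla r|\le E,\qquad \int m|P|\le\varepsilon(E+\mathcal D),\\
\psi(1-\psi)+|u-(2\psi-1)|^2\le C\varepsilon m,\qquad \int m\big(h^2+\beta^2P^2+|\beta'|P^2\big)\le C\mathcal D .
\end{gathered} \tag{12}$$

Itô's formula gives $d\psi=m\,dr+2\alpha\beta m\,dt$. Since $\Delta\psi=m\Delta r+2\beta m(1+P)$, we obtain

$$d\psi=\big[\alpha\Delta\psi+(1-\alpha)mh\big]dt+m\,dW. \tag{13}$$

This is an exact diffuse version of (6).

We need two divergence identities. Set

$$Z=\Delta r\,\nabla r-D^2r\,\nabla r,\qquad y=\nabla r\cdot D^2r\,\nabla r,\qquad Y=|D^2r\,\nabla r|^2 .$$

Then $\nabla P=2D^2r\,\nabla r$ and $\operatorname{div}Z=(\Delta r)^2-|D^2r|^2$. For smooth functions $\gamma=\gamma(P)$ and $\Gamma=\Gamma(P)$, the product rule gives

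$$\operatorname{div}(m\gamma Z)=m\Big[\gamma\big((\Delta r)^2-|D^2r|^2\big)+2\beta\gamma\big((1+P)\Delta r-y\big)+2\gamma'(y\Delta r-Y)\Big], \tag{14}$$

$$\operatorname{div}(m\beta\Gamma\nabla r)=m\Big[(2\beta^2+\beta')(1+P)\Gamma+\beta\Gamma\Delta r+2\beta\Gamma'y\Big]. \tag{15}$$

**Proposition 1.** Let $R=\int m\big[(1-\alpha)h^2+\alpha|D^2r|^2-\alpha\beta'P^2\big]$. Then $R\ge c\mathcal D$ and

$$dE=\Big(-R+\frac12\int m|\nabla\xi|^2\Big)dt-\sum_k\Big(\int mh\,\xi_k\Big)dB^k. \tag{16}$$

There is $p>1$ such that

$$\mathbb E\sup_{t\le T}E_t^p+\mathbb E\int_0^T\mathcal D_t\,dt\le C. \tag{17}$$

*Proof.* The $L^2$ gradient of $E$ is $m'(1+P/2)-\operatorname{div}(m\nabla r)=-mh$. By (11) and (1), the drift of $E$ is

$$-\int mh(h+\alpha\beta P)+\alpha\int m''(1+P/2)+\frac12\int m|\nabla\xi|^2 .$$

Add (14) with $\gamma=1$ to (15) with $\Gamma=P-2$. The sum is

$$m\big[(\Delta r)^2-|D^2r|^2+3\beta P\Delta r+(2\beta^2+\beta')(P^2-P-2)\big].$$

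It integrates to zero. Since $m''=2(2\beta^2+\beta')m$, this says

$$\int m''(1+P/2)=\int m\big[h^2+\beta Ph-|D^2r|^2+\beta'P^2\big],$$

which proves (16).

Next, $\beta'<0$ and $\beta^2+\theta|\beta'|=\theta^2\varepsilon^{-2}$. Also $\beta^2P^2\le2h^2+2d|D^2r|^2$. Hence $R\ge c\mathcal D$.

As in [BBP], the dissipation controls the quadratic variation:

$$\sum_k\Big(\int mh\,\xi_k\Big)^2\le2\alpha\int m\int mh^2\le\frac{4\alpha}{1-\alpha}\,E\,R .$$

For $p_0=\frac{1+\alpha}{2\alpha}>1$, the drift of $E^{p_0}$ is therefore at most $CE^{p_0}$. So $e^{-Ct}E_t^{p_0}$ is a nonnegative supermartingale, and $\mathbb P(\sup_tE_t>L)\le CL^{-p_0}$. This bounds the first term in (17) for $1<p<p_0$. The second bound follows by localising (16) and taking expectations. ∎

## 3. Compactness

By (12) and (17), $\sup_t\|\psi_t\|_{BV}$ is bounded in probability. So, with probability close to one, the path $\psi$ stays in a fixed compact subset of $L^1$.

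Fix a smooth $\varphi$. By (13), the square of the drift of $\int\psi\varphi$ is at most $C_\varphi(1+E\mathcal D)$. The density of its quadratic variation is at most $C_\varphi E^2$. Stop when $E_t+\int_0^t\mathcal D$ reaches a large level and apply Kolmogorov's criterion. This shows that $\int\psi\varphi$ is tight in $C([0,T])$. On a compact subset of $L^1$, countably many such functionals generate the topology. Hence $\psi^\varepsilon$ is tight in $C([0,T];L^1)$.

By Skorokhod's theorem, along a subsequence and on a new probability space,

$$(\psi^\varepsilon,B^\varepsilon)\to(\chi,B)\quad\text{a.s. in }C([0,T];L^1)\times C([0,T];\mathbb R^{\mathbb N}).$$

The solution of (11) is a measurable function of its noise. So $\psi^\varepsilon$ still comes from the solution $r^\varepsilon$ driven by $B^\varepsilon$.

By (12), $\chi$ takes values in $\{0,1\}$. Along a further subsequence, $u^\varepsilon\to2\chi-1$ a.s. in $C([0,T];L^1)$. Lower semicontinuity gives

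$$\operatorname{Per}\chi_t\le\liminf_{\varepsilon\to0}E^\varepsilon_t\quad\text{for all }t, \tag{18}$$

so $\mathbb E\sup_t\operatorname{Per}\chi_t<\infty$.

We use the usual augmentation of the filtration generated by $(\chi,B)$. The increments of $B^\varepsilon$ after time $t$ are independent of $(\psi^\varepsilon,B^\varepsilon)|_{[0,t]}$. This property passes to the limit, so the $B^k$ are Brownian motions in this filtration.

## 4. The noise forces multiplicity one

Fix a smooth, nonnegative, radially nonincreasing function $K$ supported in the unit ball of $\mathbb R^d$. Normalise it to have integral $1$ over a hyperplane through the origin. For $0<\ell<1/4$ let $K_\ell(x)=\ell^{1-d}K(x/\ell)$. Then

$$\int K_\ell=C\ell,\qquad |\nabla K_\ell*f|\le1\quad\text{whenever }0\le f\le1. \tag{19}$$

The second bound holds because $\int(\partial_eK_\ell)_+=\int_{e^\perp}K_\ell=1$ for every unit vector $e$.

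The following deterministic lemma says that the diffuse interface has density at least one.

**Lemma 2.** For every smooth $r$,

$$E\le\int m\,(K_\ell*m)+C\sqrt\ell\,(E+\mathcal D)+C_\ell\,\varepsilon(1+E)(E+\mathcal D), \tag{20}$$

with $C$ independent of $\ell$. Moreover,

$$\Big|\int\Big(\frac\varepsilon2|\nabla u|^2+\frac{(1-u^2)^2}{2\varepsilon}\Big)-\frac43E\Big|\le C\varepsilon(E+\mathcal D). \tag{21}$$

*Proof.* By Sard's theorem, almost every $s$ is a regular value of $r$. Let $\mu^s$ be the surface measure of $\{r=s\}$. Let $\|\cdot\|_*$ be the norm on measures dual to $\max(\|\varphi\|_\infty,\operatorname{Lip}\varphi)$.

*Step 1: the level sets are close to each other.* For regular values $s<s'$, apply the divergence theorem to $\varphi\nabla r$ on $\{s<r<s'\}$. This gives

$$\|\mu^s-\mu^{s'}\|_*\le\int_{\{s<r<s'\}}\big(|\nabla r|+|\Delta r|\big)+\int\big||\nabla r|-1\big|\,d(\mu^s+\mu^{s'}).$$

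Integrate against $m(s)m(s')$ over $s<s'$. The first term becomes $\int\psi(1-\psi)(|\nabla r|+|\Delta r|)$. By the coarea formula, the second becomes $\int m|\nabla r|\,\big||\nabla r|-1\big|\le\int m|P|$. Also $\int m(s)\mu^s\,ds=m|\nabla r|\,dx$. Using (12), we conclude that

$$\int_{\mathbb R}m(s)\,\|\mu^s-m\,dx\|_*\,ds\le C\varepsilon(E+\mathcal D). \tag{22}$$

The integral in (21) equals $\int\rho(r)(1+P/2)$, where $\rho(s)=\varepsilon^{-1}\operatorname{sech}^4(s/\varepsilon)$. Here $\rho\le Cm$ and $\int_{\mathbb R}\rho=4/3$. Up to an error $C\int m|P|$, the integral is $\int\rho(s)\mu^s(\mathbb T)\,ds$. So (21) follows from (22).

*Step 2: density of one level set.* Let $\kappa$ be the mean curvature of $\{r=s\}$. Call a point $x$ of this hypersurface *good* if

$$\int_{B_a(x)}|\kappa|\,d\mu^s\le\ell^{-1/2}\mu^s(B_a(x))\quad\text{for all }a\le\ell .$$

By the Besicovitch covering theorem, the other points have $\mu^s$-measure at most $C\sqrt\ell\int|\kappa|\,d\mu^s$.

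The monotonicity formula [Si, §17] states that

$$\frac d{da}\big(a^{1-d}\mu^s(B_a(x))\big)\ge-a^{1-d}\int_{B_a(x)}|\kappa|\,d\mu^s$$

in the sense of distributions. At a good point it gives $\mu^s(B_a(x))\ge e^{-\sqrt\ell}\omega_{d-1}a^{d-1}$ for $a\le\ell$, where $\omega_{d-1}$ is the volume of the unit ball of $\mathbb R^{d-1}$. By the layer-cake formula, $K_\ell*\mu^s(x)\ge e^{-\sqrt\ell}$.

Define $\Psi(\mu)=\int\min(1,K_\ell*\mu)\,d\mu$. We have shown that

$$\mu^s(\mathbb T)\le\Psi(\mu^s)+C\sqrt\ell\int(1+|\kappa|)\,d\mu^s. \tag{23}$$

*Step 3: averaging.* For nonnegative measures $\mu,\mu'$,

$$|\Psi(\mu)-\Psi(\mu')|\le C_\ell\,(1+\mu'(\mathbb T))\,\|\mu-\mu'\|_* .$$

Indeed, the two integrands differ by at most $\min(1,C_\ell\|\mu-\mu'\|_*)$. Also $\mu(\mathbb T)\le\mu'(\mathbb T)+\|\mu-\mu'\|_*$, and the integrand for $\mu'$ has Lipschitz constant at most $C_\ell\mu'(\mathbb T)$.

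Use this in (23) with $\mu'=m\,dx$, and integrate against $m(s)\,ds$. Since $|\nabla r||\kappa|\le C|D^2r|$, the coarea formula, (22) and (12) give (20). ∎

**Proposition 3.** $E^\varepsilon\to\operatorname{Per}\chi$ in $L^1(\Omega\times(0,T))$. In particular, (10) holds.

*Proof.* Apply Itô's formula to $\int\psi\,(K_\ell*\psi)$. By (13), its drift is

$$-2\alpha\int\nabla\psi\cdot(K_\ell*\nabla\psi)+2(1-\alpha)\int mh\,(K_\ell*\psi)+\sum_k\int m\xi_k\,\big(K_\ell*(m\xi_k)\big).$$

Its local martingale part is a martingale, by (17). We have $0\le K_\ell*\psi\le C\ell$. For $|x-x'|\le\ell$,

$$\xi(x)\cdot\xi(x')=2\alpha-\tfrac12|\xi(x)-\xi(x')|^2\ge2\alpha-C\ell^2 .$$

Taking expectations and using (17), we find

$$(2\alpha-C\ell^2)\,\mathbb E\int_0^T\!\!\int m\,(K_\ell*m)\le2\alpha\,\mathbb E\int_0^T\!\!\int\nabla\psi\cdot(K_\ell*\nabla\psi)+C\ell .$$

For fixed $\ell$, the inner integral on the right equals $-\int\psi\,(\Delta K_\ell*\psi)$. As $\varepsilon\to0$ it converges boundedly to $\int(\nabla K_\ell*\chi)\cdot\nu\,d\mu$. By (19), this limit is at most $\operatorname{Per}\chi$.

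In (20) we may replace the last term by its minimum with $E$. By (17), this minimum tends to zero in measure on $\Omega\times(0,T)$ and is uniformly integrable. Therefore, for small $\ell$,

$$\limsup_{\varepsilon\to0}\mathbb E\int_0^TE^\varepsilon_t\,dt\le\frac{2\alpha\,\mathbb E\int_0^T\operatorname{Per}\chi_t\,dt+C\ell}{2\alpha-C\ell^2}+C\sqrt\ell .$$

Since $\alpha>0$, the right side tends to $\mathbb E\int_0^T\operatorname{Per}\chi_t\,dt$ as $\ell\to0$.

On the other hand, $(\operatorname{Per}\chi-E^\varepsilon)_+\to0$ in $L^1$, by (18) and dominated convergence. The two facts give convergence in $L^1$. Then (10) follows from (21) and (17). ∎

We pass to a subsequence along which $E^\varepsilon_t\to\operatorname{Per}\chi_t$ for a.e. $(\omega,t)$.

## 5. Curvature and the limit equation

Let $\lambda\in C_c^\infty((-\frac12,\frac12);[0,1])$ equal $1$ near $0$. Define

$$\Pi_\varepsilon=I-\frac{\nabla r\otimes\nabla r}{|\nabla r|^2},\qquad A_\varepsilon=\lambda(P)\,\Pi_\varepsilon D^2r\,\Pi_\varepsilon,$$

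with $A_\varepsilon=0$ where $\lambda(P)=0$. Call $f(x,z)$ *admissible* if it is continuous, and Lipschitz in $z\in\mathbb R^d$ uniformly in $x$.

**Lemma 4.** Let $r^\varepsilon$ be a deterministic sequence of smooth functions, with $\varepsilon\to0$. Suppose that $\psi^\varepsilon\to\chi\in BV(\mathbb T;\{0,1\})$ in $L^1$, that $E^\varepsilon\to\operatorname{Per}\chi$, and that $\mathcal D^\varepsilon$ is bounded. Then $\chi$ has a weak second fundamental form $A$. For admissible $f$ and continuous $\varphi$,

$$\int mf(x,\nabla r)\to\int f(x,\nu)\,d\mu,\qquad \int mh\varphi\to\int H\varphi\,d\mu, \tag{24}$$

and

$$\int q(A)\,d\mu\le\liminf\int m\,q(A_\varepsilon). \tag{25}$$

*Proof.* We use measure-function pairs, as in [Hu]. Since $\int m|P|\to0$, the measures $m\,dx$, $m|\nabla r|\,dx$ and $m|\nabla r|^2dx$ have the same weak limit points. Each limit point dominates $\mu$ and has mass $\operatorname{Per}\chi$, so it equals $\mu$. Also $m\nabla r\,dx=\nabla\psi\,dx\to\nu\mu$. Hence, for every continuous vector field $X$,

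$$\int m|\nabla r-X|^2\to\int|\nu-X|^2d\mu. \tag{26}$$

Write $g_\varepsilon\rightharpoonup g$ if $\int m|g_\varepsilon|^2$ is bounded and $mg_\varepsilon\,dx\to g\mu$ weakly. By duality, every sequence with $\int m|g_\varepsilon|^2$ bounded has such a subsequence, with $g\in L^2(\mu)$. Integrals of nonnegative quadratic forms are lower semicontinuous under this convergence. Furthermore,

$$\int m\,g_\varepsilon f(x,\nabla r)\to\int g\,f(x,\nu)\,d\mu\quad\text{for admissible }f. \tag{27}$$

To see this, replace $\nabla r$ and $\nu$ by a continuous $X$ close to $\nu$ in $L^2(\mu)$. The error is controlled by Cauchy–Schwarz and (26).

Along a subsequence, $D^2r\rightharpoonup S$ and $\beta P\rightharpoonup j$. So $h\rightharpoonup H:=\operatorname{tr}S+j$ and $A_\varepsilon\rightharpoonup A:=\Pi S\Pi$.

With $\gamma(P)=\lambda(P)P$ we have

$$\operatorname{div}(m\gamma\nabla r)=m\big[2\lambda(1+P)\beta P+2\gamma'y+\gamma\Delta r\big].$$

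The left side tends to zero in distributions. By (27), the right side tends to $2(j+\nu\cdot S\nu)\mu$. Thus $H=\operatorname{tr}S-\nu\cdot S\nu=\operatorname{tr}A$.

Let $\mathsf T(z)=\frac12(1+|z|^2)I-z\otimes z$, so that $\mathsf T(\nu)=\Pi$. Direct differentiation gives $\operatorname{div}(m\mathsf T(\nabla r))=-mh\nabla r$. Hence

$$\int m\,\mathsf T(\nabla r):\nabla X=\int mh\,\nabla r\cdot X .$$

For fixed $X$ the limit of this identity is (4). For the quadratic terms we use (27) with $g_\varepsilon=\nabla r$.

Now take $X_j=\Phi_{ij}(x)N_i(\nabla r)$, where $N\in C_c^\infty(\mathbb R^d;\mathbb R^d)$ equals $z/|z|$ near the unit sphere. Since $DN(\nu)=\Pi$, the limit given by (27) is (5).

Identities (4) and (5) determine $H$ and $A$, so these do not depend on the subsequence. This proves (24) and (25). ∎

**Proof of (i) and (ii) in Definition 1.** By Fatou's lemma and (17), $\liminf\mathcal D^\varepsilon_t$ is integrable on $\Omega\times(0,T)$. For a.e. $(\omega,t)$, Lemma 4 applies along every subsequence on which $\mathcal D_t^\varepsilon$ is bounded. It gives $\int|A|^2d\mu_t\le C\liminf\mathcal D^\varepsilon_t$, which proves (i).

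The set $\{\mathcal D^\varepsilon>L\}$ has measure at most $C/L$. So both convergences in (24) hold in measure on $\Omega\times(0,T)$. Their left sides are bounded by $CE$ and $C(E\mathcal D)^{1/2}$, which are bounded in $L^p$ and $L^{2p/(p+1)}$ respectively. Hence

$$\text{both convergences in (24) hold in }L^1(\Omega\times(0,T)). \tag{28}$$

Test (13) with $\varphi$. By (28), the drift converges to the drift in (6).

The $\ell^2$-valued integrands $\int m\varphi\xi$ converge in measure to $\int\varphi\xi\,d\mu$. Their suprema in time are bounded in probability. So they converge in probability in $L^2(0,T;\ell^2)$. Together with the convergence of the driving Brownian motions, this implies that the stochastic integrals converge in probability in $L^2(0,T)$ [DGT, Lemma 2.1].

Thus (6) holds for a.e. $t$, and by continuity for all $t$. ∎

## 6. The sharp energy inequality

Passing to the limit in (16) would give the source term $\frac12|\nabla\xi|^2$ instead of $\frac12|\Pi\nabla\xi|^2$. That is too weak for Theorem B. The excess arises because the normal derivative of the noise stretches the transition layer. We remove it with a corrector.

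Fix $\eta\in(0,\frac12)$. Choose $\lambda$ as in Section 5, supported in $(-\eta,\eta)$ and satisfying

$$|P\lambda'(P)|+|P^2\lambda''(P)|\le\eta .$$

A slowly varying function of $\log|P|$ has this property. In this section, constants do not depend on $\eta$.

**Proposition 5.** There is a martingale $M^\varepsilon$ with $M^\varepsilon_0=0$ such that

$$\Xi_t^\varepsilon:=E_t+\int_0^t\Big(\eta\mathcal D+\int m\Big[q(A_\varepsilon)-\tfrac12|\nabla\xi|^2+\tfrac12\lambda(P)|\nabla r\cdot\nabla\xi|^2\Big]\Big)ds$$

satisfies, for all $t\le T$,

$$\Xi^\varepsilon_t\le E(r_0^\varepsilon)+M^\varepsilon_t+C\eta\Big(\sup_sE_s+\int_0^T\mathcal D_s\,ds\Big). \tag{29}$$

*Proof.* Write $\approx$ for equality up to an error bounded by $C\eta(E+\mathcal D)$. Let $G(P)=\lambda(P)P^2/8$. It is supported in $|P|<\eta$, and

$$|G|\le\eta|P|,\qquad G'=P\big(\lambda/4+O(\eta)\big),\qquad G''=\lambda/4+O(\eta).$$

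*Step 1: the drift of the corrector.* From (11),

$$dP=\Big[\Delta P-2|D^2r|^2+2(1+\alpha)\big(\beta\nabla r\cdot\nabla P+\beta'(1+P)P\big)+|\nabla\xi|^2\Big]dt+2\nabla r\cdot\nabla dW .$$

The covariation of $r(x)$ and $P(x)$ vanishes, because $\sum_k\xi_k\nabla\xi_k=0$. Integration by parts gives

$$\int mG'\big[\Delta P+2(1+\alpha)\beta\nabla r\cdot\nabla P\big]=-4\int mG''Y-\alpha\int G\,\big[m'\Delta r+m''(1+P)\big].$$

Since $dm=m'dr+\alpha m''dt$, the drift of $\int mG$ is

$$\begin{aligned}
&\int G\Big[(1-\alpha)m'\Delta r+\big((1+\alpha)\beta m'-\alpha m''\big)P\Big]\\
&+\int mG'\Big[2(1+\alpha)\beta'(1+P)P-2|D^2r|^2+|\nabla\xi|^2\Big]+\int mG''\Big[2|\nabla r\cdot\nabla\xi|^2-4Y\Big].
\end{aligned}$$

The first line is $\approx0$, because $|m'|\le Cm/\varepsilon$, $|m''|\le Cm/\varepsilon^2$ and $|G|\le\eta|P|$. So this drift is

$$\approx\int m\lambda\Big[\tfrac{1+\alpha}2\beta'P^2-Y+\tfrac12|\nabla r\cdot\nabla\xi|^2\Big].$$

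By (16), the drift of $E-\int mG$ is therefore

$$\approx-Q+\frac12\int m\big(|\nabla\xi|^2-\lambda|\nabla r\cdot\nabla\xi|^2\big),$$

where

$$Q=(1-\alpha)\int m\Big[h^2-\lambda\big(Y-\tfrac12\beta'P^2\big)\Big]+\alpha\int m\big[|D^2r|^2-\lambda Y\big]+\alpha\int m(1-\lambda)|\beta'|P^2 .$$

*Step 2: a lower bound for $Q$.* Add (14) with $\gamma=\lambda P$ to (15) with $\Gamma=\lambda P^2/2$, and integrate. This gives

$$\int m\lambda\Big[2y\Delta r-2Y+2\beta P\Delta r+\beta^2P^2+\tfrac12\beta'P^2\Big]\approx0 .$$

Equivalently,

$$\int m\lambda\Big[h^2-Y+\tfrac12\beta'P^2\Big]\approx\int m\lambda\big[(\Delta r-y)^2+Y-y^2\big].$$

Where $\lambda\ne0$ we have $|\nabla r|^2=1+O(\eta)$. There, with $S_\varepsilon=\Pi_\varepsilon D^2r\,\Pi_\varepsilon$,

$$\begin{gathered}
Y-y^2\ge-C\eta|D^2r|^2,\qquad |\Delta r-y-\operatorname{tr}S_\varepsilon|\le C\eta|D^2r|,\\
|D^2r|^2-Y\ge|S_\varepsilon|^2-C\eta|D^2r|^2 .
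\end{gathered}$$

Since $0\le\lambda\le1$ and $A_\varepsilon=\lambda S_\varepsilon$, we conclude that

$$Q\ge\int m\lambda\,q(S_\varepsilon)-C\eta(E+\mathcal D)\ge\int m\,q(A_\varepsilon)-C\eta(E+\mathcal D).$$

Finally, $0\le\int mG\le\eta E$. This proves (29), with $M^\varepsilon$ the local martingale part of $E-\int mG$. This local martingale is bounded by $C(\sup_sE_s+\int_0^T\mathcal D_s\,ds)$, which is integrable. So it is a martingale. ∎

**Proof of (iii) in Definition 1.** Fix times $0<t_1<\dots<t_n=T$. Let $f_i$ be continuous $[0,1]$-valued functions of the path $(\psi,B)|_{[0,t_i]}$, with $f_n=1$. Put

$$w_i=f_i\prod_{j<i}(1-f_j).$$

These weights are adapted and sum to one. Hence $\mathbb E\sum_iw_iM^\varepsilon_{t_i}=\mathbb EM^\varepsilon_T=0$. By (29) and (17),

$$\mathbb E\sum_iw_i(\psi^\varepsilon,B^\varepsilon)\,\Xi^\varepsilon_{t_i}\le E(r_0^\varepsilon)+C\eta .$$

Let $\varepsilon\to0$. The terms containing $\nabla\xi$ converge by (28). For a.e. $(\omega,t)$,

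$$\liminf\Big(\eta\mathcal D+\int m\,q(A_\varepsilon)\Big)\ge\int q(A)\,d\mu .$$

This follows from (25), because $\mathcal D$ is bounded along any subsequence realising a finite lower limit. Use (18) and Fatou's lemma, and then let $\eta\to0$. We obtain

$$\mathbb E\sum_iw_i(\chi,B)\,\Xi_{t_i}\le e_0 .$$

Since $\sup_t|\Xi_t|$ is integrable, this extends by approximation to measurable $f_i$.

Given a stopping time $\sigma\le T$, let $\sigma_N=\min\big(T,2^{-N}(\lfloor2^N\sigma\rfloor+1)\big)$. Up to a null set, the event $\{\sigma_N=t_i\}$ is determined by the path on $[0,t_i]$. Taking its indicator as $f_i$ for $i<n$ gives $\mathbb E\,\Xi_{\sigma_N}\le e_0$.

The paths of $\Xi$ are lower semicontinuous, because $\chi$ is continuous in $L^1$. So Fatou's lemma gives $\mathbb E\,\Xi_\sigma\le e_0$. This completes the proof of Theorem A. ∎

## 7. Proof of Theorem B

In this section constants may depend on the bounds in Definition 2. Put

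$$n=\nabla\delta,\qquad \bar A=D^2\delta,\qquad \bar H=\Delta\delta,\qquad v=\xi-\bar\xi,\qquad \tau=\nu-n,\qquad e=|\delta|+|\tau| .$$

**Step 1: identities in the tube $\{|\delta|<\varrho\}$.** Differentiating $|n|^2=1$ in space gives

$$\bar An=0,\qquad n\cdot\nabla\bar H=-|\bar A|^2,\qquad D^3\delta(n,n,\cdot)=0 .$$

The drift and diffusion coefficients of $|\nabla\delta_t(x)|^2$ vanish at almost all times for which $x$ is in the tube. Using a countable dense set of points $x$, we get for a.e. $(\omega,t)$

$$n\cdot\nabla\bar\xi=0,\qquad n\cdot\nabla b=-\tfrac12|\nabla\bar\xi|^2 .$$

So $\bar\xi$ is constant along the normal lines to $\Sigma_t$. It follows that

$$|\bar\xi|^2=2\alpha,\qquad \bar\xi\cdot\Delta\bar\xi=-|\nabla\bar\xi|^2,\qquad n\cdot D^2\bar\xi_k\,n=0 .$$

Also $n\cdot\tau=-|\tau|^2/2$, so $\nu\cdot n=1+O(e^2)$ and $\Pi n=-\tau+O(e^2)$.

If a function $g$ with bounded $C^2$ norm vanishes on $\Sigma_t$, then $g=O(|\delta|)$ and $\nabla g=(n\cdot\nabla g)n+O(|\delta|)$. Hence

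$$\Pi\nabla g=O(e),\qquad \tau\cdot\nabla g=O(e^2).$$

This applies to $g=v$ and to $g=b-\bar H$.

**Step 2: the relative entropy.** Choose a smooth $F$ with $F(s)=s-s^3/3$ for $|s|\le\varrho$. We also require $0\le F'\le1-\varrho^2$ for $|s|\ge\varrho$, and $\operatorname{supp}F'\subset(-2\varrho,2\varrho)$. Put $w=F(\delta)$ and

$$\mathcal E_t=\int(1-\nu\cdot\nabla w)\,d\mu_t=\operatorname{Per}\chi_t+\int\chi_t\,\Delta w_t .$$

The integrand $1-\nu\cdot\nabla w$ is at least $ce^2$ in the tube and at least $c$ outside it. Also $\mathcal E_0=0$.

For a smooth-valued Itô process $dg=b_g\,dt+\sum_k s_{g,k}\,dB^k$, define

$$L[g]=-\nu\cdot\nabla b_g+(1-\alpha)H\Delta g-\alpha\,\nu\cdot\nabla\Delta g+\xi\cdot\Delta s_g .$$

By (6) and Itô's product rule in $H^{-N}\times H^N$ with $N$ large, the drift of $\int\chi\Delta w$ is $\int L[w]\,d\mu$. This process is bounded and its drift is integrable, so its local martingale part is a martingale. Adding the energy inequality (iii), with $e_0=\operatorname{Per}\chi_0$, gives

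$$\mathbb E\,\mathcal E_{t\wedge\sigma}\le\mathbb E\int_0^{t\wedge\sigma}\!\!\int J\,d\mu_s\,ds,\qquad J=-q(A)+\tfrac12|\Pi\nabla\xi|^2+L[w]. \tag{30}$$

**Step 3: expansion in the tube.** Write $\equiv$ for equality up to an error bounded by $C(e^2+e|A-\bar A|)$.

The process $g=-\delta^3/3$ has

$$b_g=-\delta^2b-2\alpha\delta,\qquad s_g=-\delta^2\bar\xi,\qquad \Delta g=-2\delta-\delta^2\bar H .$$

Since $\xi\cdot\bar\xi=2\alpha-|v|^2/2$, the four terms of $L[g]$ give

$$L[-\delta^3/3]\equiv(2\alpha+2\delta\bar H)-2(1-\alpha)\delta\bar H+2\alpha(1+\delta\bar H)-4\alpha(1+\delta\bar H)=0 .$$

So $L[w]\equiv L[\delta]$. By Step 1,

$$L[\delta]\equiv(1-\alpha)H\bar H+\alpha|\bar A|^2-(1+\alpha)\,\tau\cdot\nabla\bar H-\tfrac12|\nabla\bar\xi|^2+v\cdot\Delta\bar\xi,$$

$$\tfrac12|\Pi\nabla\xi|^2\equiv\tfrac12|\nabla\bar\xi|^2+\sum_k\Pi\nabla\bar\xi_k\cdot\nabla v_k .$$

Let $N[X]=H\nu\cdot X-\Pi:\nabla X$. The following three functions are defined on all of $\mathbb T$ and have zero $\mu$-integral, by (4) and (5). Their expansions in the tube again follow from Step 1:

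$$\begin{aligned}
N_1&=N[\bar Hn]\equiv H\bar H-\bar H^2+\tau\cdot\nabla\bar H,\\
N_2&=A:\bar A+\nu_i\Pi_{jk}\partial_k\bar A_{ij}-H\,\nu\cdot\bar A\nu\equiv A:\bar A-|\bar A|^2+\tau\cdot\nabla\bar H,\\
N_3&=N\Big[\sum_kv_k\nabla\bar\xi_k\Big]\equiv-\sum_k\Pi\nabla\bar\xi_k\cdot\nabla v_k-v\cdot\Delta\bar\xi .
\end{aligned}$$

Put $\tilde J=J+(1-\alpha)N_1+2\alpha N_2+N_3$. The noise terms cancel, and so do the multiples of $\tau\cdot\nabla\bar H$. What remains is

$$\tilde J\equiv-(1-\alpha)(H-\bar H)^2-\alpha|A-\bar A|^2 .$$

By Young's inequality, $\tilde J\le Ce^2$ in the tube. Outside the tube, $\tilde J\le-\alpha|A|^2+C(1+|A|)\le C$. Therefore

$$\int J\,d\mu=\int\tilde J\,d\mu\le C\mathcal E .$$

**Step 4: conclusion.** By (30) and Gronwall's lemma, $\mathcal E_{t\wedge\sigma}=0$ almost surely for each $t$. Then $\mu_{t\wedge\sigma}$ is concentrated on $\Sigma_{t\wedge\sigma}$. So $\chi_{t\wedge\sigma}$ is constant on each component of the complement.

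On each component, $|\delta|$ attains its maximum at a critical point, where $|\delta|\ge2\varrho$. So each component contains a ball of radius $\varrho$. It follows that

$$\|\chi_{t\wedge\sigma}-\bar\chi_{t\wedge\sigma}\|_{L^1}\in\{0\}\cup[c,\infty)$$

almost surely for all rational $t$. This function of $t$ is continuous and starts at zero, so it vanishes identically. This proves the first assertion.

For the second assertion, the classical solution is a measurable function of $B$. It therefore defines a classical solution on the limit space of Section 3, where it agrees with $\chi$ up to $\sigma(B)$.

The $B^\varepsilon$ have a fixed law and converge almost surely to $B$. By Lusin's theorem,

$$(\sigma,\bar\chi_{\cdot\wedge\sigma})(B^\varepsilon)\to(\sigma,\bar\chi_{\cdot\wedge\sigma})(B)$$

in probability in $[0,T]\times C([0,T];L^1)$. Hence, along the subsequence of Theorem A,

$$\sup_{t\le\sigma(B^\varepsilon)}\big\|u^\varepsilon_t-\big(2\bar\chi_t(B^\varepsilon)-1\big)\big\|_{L^1}\to0$$

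in probability. This random variable has the same law as its counterpart on the original space. Every sequence $\varepsilon\to0$ has such a subsequence, so the whole family converges. ∎
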